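\documentclass[12pt,leqno]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prob}[thm]{Problem}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\N}{\mathbb N}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\cC}{\mathcal C}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\vp}{\varepsilon}
\newcommand{\coo}{c_{00}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\ran}{\operatorname{ran}}
\newcommand{\Rad}{\operatorname{Rad}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title[Unconditional homogeneity]{A uniformly convex space isomorphic to all its unconditional subquotients}
\author{Claude}
\date{Autonomous unpublished manuscript}

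\begin{document}

\begin{abstract}
For every $q>2$ we construct a uniformly convex space of type $2$ and cotype $q$, with a subsymmetric basis and no copy of any $\ell_p$, such that every infinite dimensional subspace of a quotient of it which has an unconditional basis is isomorphic to the whole space. Thus the isomorphism types of unconditional subspaces and quotients do not characterize Hilbert space.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We first explain how our result relates to the homogeneous space problem and to the classification program which grew out of its solution.

\subsection{Gowers' program and its most regular class}

A Banach space isomorphic to all its infinite dimensional subspaces is isomorphic to $\ell_2$. The proof has two halves. By Gowers' dichotomy \cite{G} and the work of Gowers and Maurey \cite{GM}, such a space has an unconditional basis. By a theorem of Komorowski and Tomczak-Jaegermann \cite{KT}, it then contains either $\ell_2$ or a subspace without an unconditional basis.

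Gowers went on to propose a classification of Banach spaces up to subspaces. Ferenczi and Rosendal \cite{FR} obtained six inevitable classes. Spaces of the two missing types, (2) and (4), were found by Ferenczi and Schlumprecht \cite{FS} and by Argyros, Manoussakis and Pelczar-Barwacz \cite{AMP}. Type (6) consists of the minimal spaces with an unconditional basis. It contains $c_0$ and $\ell_p$, but also Schlumprecht's space $S$ \cite{S}. One would like a further dichotomy which singles out the classical spaces by the isomorphisms between their well behaved subspaces.

\subsection{Equivalence and isomorphism}

For equivalence of bases such results are known. By Zippin's theorem \cite[I, 2.a.9]{LT}, only the bases of $c_0$ and $\ell_p$ are equivalent to all their normalized block sequences. For unconditional bases this extends to permutative equivalence \cite{BCLT}. For Hilbert space there is the following theorem.

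\begin{thm}[Ferenczi \cite{F2}]\label{T:F}
A space with an unconditional basis is either isomorphic to $\ell_2$, or has continuum many subspaces or continuum many quotients with normalized unconditional bases, no two of which are permutatively equivalent.
\end{thm}

The isomorphic version of Zippin's theorem is the \emph{block homogeneous problem}: must a space which is isomorphic to all its block subspaces be $c_0$ or $\ell_p$? See \cite[Question 2.9]{F1} and \cite[Problem 6]{DLT}, and \cite{F2} for the version with disjointly supported vectors. The isomorphic version of Theorem \ref{T:F} concerns a much stronger property. A \emph{subquotient} of a space is a subspace of one of its quotients.

\begin{defin}
A space with an unconditional basis is \emph{unconditionally homogeneous} if it is isomorphic to each of its infinite dimensional subquotients which has an unconditional basis.
\end{defin}

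The spaces $\ell_p$, $p\ne2$, fail this property. For instance, if $1\le p<r<2$, then $(\bigoplus_n\ell_r^n)_{\ell_p}$ embeds into $\ell_p$ and is not isomorphic to it. We know of no earlier example other than $\ell_2$, even if only subspaces are considered and no convexity is required.

\subsection{The main result}

\begin{thm}\label{T:main}
For every $2<q<\infty$ there is a space $Z_q$ with a normalized $1$-unconditional and $1$-spreading basis such that
\begin{itemize}
\item[(a)] $Z_q$ is uniformly convex and uniformly smooth, has type $2$ and cotype $q$, and contains no copy of any $\ell_p$;
\item[(b)] every infinite dimensional subquotient of $Z_q$ with a $K$-unconditional basis is isomorphic to $Z_q$, with a constant depending only on $q$ and $K$.
\end{itemize}
\end{thm}

The proof is completed in Section \ref{S:Z} and applies to real and complex scalars. So when permutative equivalence is replaced by isomorphism, the continuum in Theorem \ref{T:F} can drop to one. Also, the second half of the solution of the homogeneous space problem cannot be carried out among spaces with unconditional bases, even with the help of quotients and uniform convexity.

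\subsection{Comments on the construction}

We build an auxiliary lattice $X$ and obtain $Z_q$ as a Calder\'on product. Square functions show that an unconditional subquotient of $Z_q$ comes from norms of the form
\begin{equation}\label{E:intro}
c\mapsto\inf\Big\{\Big\|\sum|c_i|z_i\Big\|_X:z_i\in\Omega_i\Big\},
\end{equation}
where the $\Omega_i$ are convex sets of positive vectors arranged in finite blocks. The main task is to make every such norm, although it is defined from $X$ itself, appear on a complemented sublattice of every positive block subspace of $X$.

As in $S$, the behavior of a block is described by countably many numbers, which record its size at different scales. We call this list a profile. Because of the infimum in \eqref{E:intro}, a vector must have a convex set of profiles rather than a single one. We therefore define the norm by a minimization, in which a generic sequence of inequalities bounds each scale in terms of earlier ones. Genericity lets us imitate any block in \eqref{E:intro} by a complemented one.

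Unrestricted iteration of these inequalities would allow the behavior of Tsirelson's space. To prevent it, each scale also carries a rank, which increases whenever one of the generic inequalities is used. Averaging then removes their effect one rank at a time.

Several ideas come from earlier work.
\begin{itemize}
\item Weighted scales and repeated averages are used in \cite{S,AD}.
\item Corollary \ref{C:compare} extends the principle that rapidly increasing sequences behave like the unit vector basis; see \cite{AS} and \cite[Proposition 5.1]{FS}.
\item The interlaced averages of Section \ref{S:sub} are modeled on the yardstick vectors of Kutzarova and Lin \cite{KL}, which are also central in \cite{FS}.
\item Odell and Schlumprecht \cite{OS} constructed a space with all finite unconditional bases in every block subspace.
\item Interpolation is used in \cite{CKKM} to obtain uniformly convex complementably minimal spaces.
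\end{itemize}

\subsection{Some notation}

We use the standard notation $\coo$, $(e_n)$, $\supp x$, $\ran x$ and $x<y$, and write $Ex$ for the restriction of $x$ to $E\subset\N$. The positive cone of $\coo$ is $\coo^+$. Products, powers and inequalities of functions are pointwise, and a number also denotes a constant function. A \emph{lattice} is the completion of $\coo$ under a norm such that $|x|\le|y|$ implies $\|x\|\le\|y\|$. A \emph{block cone} is the set of finite nonnegative combinations of a block sequence in $\coo^+$.

\section{Construction of the auxiliary space $X$}

\subsection{Profiles}

Put $m_1=q_1=2$ and, for $j\ge2$,
$$m_j=m_{j-1}^5,\qquad N_j=m_j^{2q_{j-1}},\qquad q_j=jN_j.$$
Let $p_j$ be conjugate to $q_j$, and put $\gamma_j=2^{-1/q_j}$ and $C_j=\prod_{i\ge j}5^{1/q_i}$. Then $\sum1/q_j<1$, $2^{-1/2}\le\gamma_j\uparrow1$ and $5\ge C_j\downarrow1$. For $j\ge2$,
\begin{equation}\label{E:par}
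m_j\ge j2^jm_{j-1}^2,\qquad N_j^{-1/q_l}\le m_j^{-2}\ \ (l<j),\qquad (jN_j)^{1/q_l}\le q_j^{1/q_j}\le2\ \ (l\ge j).
\end{equation}

Let $A=\{(j,r):j\ge1,\ r\ge0\}$. We call $(j,r)$ a \emph{label} of \emph{level} $j$ and \emph{rank} $r$, and put $w(j,r)=\gamma_j^r/m_j$.

A \emph{test} is a finitely supported $\mu:A\to\Q_+$ which vanishes on rank $0$ and has sum at least $1$. Fix finite, possibly empty, sets $M_h$ of tests, $h\in\N$, such that
\begin{itemize}
\item each $\mu\in M_h$ is supported in $\{(l,s):l<h,\ 1\le s\le h\}$, and its nonzero values are at least $1/h$;
\item each finite set of tests equals $M_h$ for infinitely many $h$.
\end{itemize}
This is possible because a given finite set satisfies the first condition for all large $h$.

For $a:A\to[0,\infty)$ put
$$t(a)=a(1,0),\qquad T_j(a)=m_ja(j,0),\qquad\Lambda_j(a)=\min_{i\le j}T_i(a).$$
For $h\ge2$, $n\ge0$, $\mu\in M_h$ and $1\le j<h$ let
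\begin{equation}\label{E:F}
F^{\mu,j}_{h,n}(a)=\sum_{l<j}\sum_s\mu(l,s)\Lambda_j(a)+\sum_{l\ge j}\sum_s\mu(l,s)\Big(\frac{\gamma_h}{\gamma_l}\Big)^na(l,s+n).
\end{equation}
Let $F_{h,n}(a)$ be the minimum of $\Lambda_{h-1}(a)$ and all these numbers. The term with $j=1$ is the one we want to impose. The others are there for Lemma \ref{L:collapse}.

The function $F_{h,n}$ is nondecreasing, concave and positively homogeneous. It depends continuously on finitely many values of $a$, all at levels below $h$. Also $F_{h,n}(1)\ge1$, and
\begin{equation}\label{E:Fshift}
F_{h,n+1}(a)\ge\gamma_hF_{h,n}(a)\quad\text{if }a(l,r+1)\ge\gamma_la(l,r)\text{ for all }l,r.
\end{equation}
Since $\Lambda_j(w)=1$, and $w\ge2^{-h}/m_{h-1}$ on the support of each $\mu\in M_h$, we obtain
\begin{equation}\label{E:Fw}
F_{h,n}(a)\ge m_{h-1}w(h,n)\quad\text{if }a\ge w.
\end{equation}

\begin{defin}
A \emph{profile} is a function $a:A\to[0,\infty)$ such that
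\begin{itemize}
\item[(P1)] $\gamma_ja(j,r)\le a(j,r+1)$ and $a(j,r)\le T_j(a)$ for all $j,r$;
\item[(P2)] $a(h,n)\le F_{h,n}(a)$ for all $h\ge2$ and $n\ge0$.
\end{itemize}
\end{defin}

A profile satisfies
\begin{equation}\label{E:bound}
a(h,n)\le T_i(a)\quad(i\le h),\qquad\text{and in particular }a\le2t(a).
\end{equation}
The nonnegative constants and $w$ are profiles. By the properties of $F_{h,n}$, the set $\cC$ of profiles is a convex cone, closed under finite maxima and pointwise limits. It is also closed under multiplication by a nonnegative nonincreasing function of the level.

\subsection{The norm}

\begin{defin}
A \emph{control} assigns to each interval $E\subset\N$ a profile $a(E)$, with $a(\emptyset)=0$, so that
\begin{equation}\label{E:super}
\sum_ia(E_i)(j,r)^{p_j}\le a(E)(j,r)^{p_j}
\end{equation}
for every label $(j,r)$ and all disjoint intervals $E_i\subset E$. Its \emph{top} is $\hat a=a(\N)$. A control is a \emph{certificate} of $x\in\coo$ if $a(\{n\})\ge2|x(n)|w$ for all $n$. We put
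$$\|x\|=\min\{t(\hat a):a\text{ is a certificate of }x\},$$
and let $X$ be the completion of $\coo$ under this norm.
\end{defin}

The map $E\mapsto2\|Ex\|_1w$ is a certificate of $x$, and the minimum is attained by pointwise compactness. Sums of controls are controls, by Minkowski's inequality. So $\|\cdot\|$ is a lattice norm, $\|x\|_\infty\le\|x\|\le\|x\|_1$, and by \eqref{E:bound} and \eqref{E:super},
\begin{equation}\label{E:lower}
\|x\|\ge\|x\|_{p_j}/m_j\qquad(j\in\N).
\end{equation}
Certificates can be carried along an increasing map of $\N$ in both directions, by taking the preimage of an interval or the interval spanned by its image. Hence $(e_n)$ is $1$-spreading. If $a$ is a certificate of $x$ and $I$ is an interval, then $E\mapsto a(E\cap I)$ is a certificate of $Ix$ with top $a(I)$.

For a profile $a$, let $a^{[j]}$ equal the constant $T_j(a)$ on the levels below $j$, and equal $a$ on the other levels.

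\begin{lem}\label{L:collapse}
If $a$ is a profile, so is $a^{[j]}$. If $a$ is a certificate of $x$, so is $E\mapsto a(E)^{[j]}$. Consequently $a(E)\ge\|Ex\|w$ for each interval $E$.
\end{lem}

\begin{proof}
Put $b=a^{[j]}$. Condition (P1) is clear. For $h\le j$ we have $b(h,n)\le T_j(a)\le F_{h,n}(b)$. Let $h>j$. If $i\ge j$, then $\Lambda_i(b)\ge\Lambda_i(a)$, so $F^{\mu,i}_{h,n}(b)\ge F^{\mu,i}_{h,n}(a)$. If $i<j$, then $\Lambda_i(b)\ge T_j(a)\ge\Lambda_j(a)$, so $F^{\mu,i}_{h,n}(b)\ge F^{\mu,j}_{h,n}(a)$. This proves (P2).

Inequality \eqref{E:super} with exponent $p_j$ implies the same inequality with any larger exponent, and $T_j(a(\{n\}))\ge2|x(n)|$. This proves the second assertion. It follows that $\|Ex\|\le T_j(a(E))$ for all $j$, and (P1) gives the last assertion.
\end{proof}

\section{Some estimates in the space $X$}

\subsection{Modifying certificates}

The first lemma says that ranks can be shifted at a bounded cost.

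\begin{lem}\label{L:shift}
For each control $a$ there is a control $a^*$ with
$$a(E)(l,r+2)\le a^*(E)(l,r)\le64\,a(E)(l,r+2)$$
for all $E,l,r$.
\end{lem}

\begin{proof}
We omit $E$. Put $\vp_l=2(\gamma_l^{-2}-1)$ and
$$a'(l,r)=\gamma_l^{-2}a(l,r+2)+\vp_l\gamma_l^ra(l,0).$$
By (P1) and $1+\vp_l\le\gamma_l^{-4}$, we have $a(l,r)\le a'(l,r)\le\gamma_l^{-6}a(l,r+2)$. The first half of (P1) passes to $a'$. So does the second, because $m_l\ge2$ gives
$$a'(l,r)\le(\gamma_l^{-2}+\vp_l/2)T_l(a)=(1+\vp_l)T_l(a)\le T_l(a').$$
Comparing the terms in \eqref{E:F} shows that $F_{h,n+2}(a)\le F_{h,n}(a')$.

Put $\lambda_l=\prod_{i>l}\gamma_i^{-6}$ and $a^*(l,r)=\lambda_la'(l,r)$. Then
$$a^*(h,n)\le\lambda_{h-1}a(h,n+2)\le\lambda_{h-1}F_{h,n}(a')\le F_{h,n}(a^*),$$
and $\lambda_0\le64$. Each value of $a^*$ is a fixed positive combination of values of $a$ at the same level, so \eqref{E:super} holds.
\end{proof}

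\begin{lem}\label{L:trim}
For $d\in\N$ and $\delta>0$ there is a finite set $\Gamma(d,\delta)\subset A$ with the following property. If $a$ is a certificate of $x$ and $\#\supp x\le d$, then $x$ has a certificate whose top is at most $\hat a+\delta t(\hat a)$ everywhere, and at most $\delta t(\hat a)$ outside $\Gamma(d,\delta)$.
\end{lem}

\begin{proof}
Choose $L$ with $2d/m_{L+1}\le\delta/2$, and put $R_l=(L-l)L$. For $l\le L$ define $a'(l,r)=a(l,r)$ if $r\le R_l$, and $a'(l,r)=\gamma_l^{r-R_l}a(l,R_l)$ otherwise. Put $a'=0$ on the levels above $L$.

Then $a'\le a$, and $a'$ satisfies (P1) and \eqref{E:super}. If $h\le L$ and $n\le R_h$, no value occurring in (P2) has changed. The case $n>R_h$ follows from \eqref{E:Fshift}. So $a'$ is a control, and
$$E\mapsto a'(E)+2\|Ex\|_1/m_{L+1}$$
is a certificate of $x$. The second summand is at most $\delta t(\hat a)/2$. By \eqref{E:bound}, so is the first outside a finite set depending only on $L$ and $\delta$.
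\end{proof}

\subsection{Gluing certificates}

For a function $\rho$ on $A$ we write $(C\rho)(l,r)=C_l\rho(l,r)$. The next proposition is our basic upper estimate.

\begin{prop}\label{P:glue}
Let $x_1,\dots,x_n$ be supported in successive finite intervals $I_1<\dots<I_n$, let $a_k$ be a certificate of $x_k$, and let $b$ be a control. Call $k$ \emph{exceptional} for a label $\alpha$ if $\hat a_k(\alpha)>b(\{k\})(\alpha)$. Assume that each label has at most one exceptional index. Then $\sum x_k$ has a certificate whose top is at most $C\hat b$ at every label without an exceptional index.
\end{prop}

\begin{proof}
Fix a label of level $l$, put $p=p_l$, and evaluate all profiles at this label. For an interval $J\subset[1,n]$ let $B(J)$ be the largest of the numbers
$$b(J)\qquad\text{and}\qquad\big(b(J_{<k})^p+\hat a_k^{\,p}+b(J_{>k})^p\big)^{1/p}\quad(k\in J),$$
where $J_{<k}$ and $J_{>k}$ are the parts of $J$ on the two sides of $k$. Then $B(\{k\})\ge\hat a_k$. Only an exceptional $k$ can give a number larger than $b(J)$. Among disjoint intervals at most one contains that $k$, and each of the others lies on one side of it. Hence $B$ satisfies \eqref{E:super}.

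For an interval $E\subset\N$ let $J_E=\{k:I_k\subset E\}$. Let $\partial E$ consist of the at most two other indices $k$ for which $I_k$ meets $E$. Put
$$e(E)=\Big(B(J_E)^p+\sum_{k\in\partial E}a_k(E)^p\Big)^{1/p}.$$
Let $E_i\subset E$ be disjoint intervals. An index $k\in\bigcup_i\partial E_i$ belongs to none of the disjoint intervals $J_{E_i}$. Its total contribution to $\sum_ie(E_i)^p$ is at most $a_k(E)^p$. If $k\notin\partial E$, then $k\in J_E$ and this contribution is at most $B(\{k\})^p$. So $e$ satisfies \eqref{E:super} as well.

Now let the label vary. The function $e(E)$ satisfies (P1), since those inequalities involve a single level and are preserved by maxima and $\ell_p$-sums. Define $e^1(E)$ by the same formulas with $p$ replaced by $1$. It is a maximum of sums of at most five profiles. So it is a profile, and $e(E)\le e^1(E)\le5^{1/q_l}e(E)$ at level $l$.

Put $a(E)=Ce(E)$. At a level $l<h$ we have $a(E)\ge C_{l+1}e^1(E)\ge C_he^1(E)$. Therefore
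$$a(E)(h,r)\le C_he^1(E)(h,r)\le F_{h,r}(C_he^1(E))\le F_{h,r}(a(E)).$$
Thus $a$ is a control. It is a certificate of $\sum x_k$, because $a(\{i\})\ge a_k(\{i\})$ for $i\in I_k$. At a label without an exceptional index, $e(\N)=b([1,n])\le\hat b$.
\end{proof}

\begin{cor}\label{C:compare}
Let $x_1,\dots,x_n$ be supported in successive finite intervals, with $\#\supp x_k\le d_k$. Let $\Gamma_0\subset\Gamma_1\subset\cdots$ satisfy $(1,0)\in\Gamma_0$ and $\Gamma_k\supset\Gamma(d_k,2^{-k})$. Let $b$ be a control and $t=t(\hat b)$. Assume that each $x_k$ has a certificate $a_k$ with
$$\hat a_k\le b(\{k\})+2^{-k}t\quad\text{on }\Gamma_{k-1}.$$
Then $\|\sum x_k\|\le20t$.
\end{cor}

\begin{proof}
We have $t(\hat a_k)\le2t$. By Lemma \ref{L:trim}, $x_k$ has a certificate with top at most $b(\{k\})+3\cdot2^{-k}t$ outside $\Gamma_k\setminus\Gamma_{k-1}$. These sets are disjoint and do not contain $(1,0)$. Apply Proposition \ref{P:glue} with the control $J\mapsto b(J)+3t\sum_{k\in J}2^{-k}$.
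\end{proof}

\subsection{Averages}

A function $\pi:A\to[0,\infty)$ is an \emph{asymptotic bound} for a sequence $(x_s)$ if there are certificates $a_s$ of $x_s$ with $\limsup_s\hat a_s\le\pi$ pointwise. Put
$$(D_N\pi)(l,r)=N^{-1/q_l}\pi(l,r).$$

\begin{lem}\label{L:average}
For $i\le d$ let $(x_{i,s})_s$ have asymptotic bound $\pi_i$, and assume that $x_{i,s}<x_{i',s'}$ whenever $s<s'$. Let $\Gamma\subset A$ be finite and $\delta>0$. Then there is an infinite set $L\subset\N$ with the following property. If $G\subset L$ has $N$ elements, $c\in\R_+^d$, and $\rho$ is a profile with $\rho\ge D_N(\sum c_i\pi_i)$, then
$$\frac1N\sum_{s\in G}\sum_{i\le d}c_ix_{i,s}$$
has a certificate whose top is at most $C(\rho+\delta\|c\|_1)$ on $\Gamma$.
\end{lem}

\begin{proof}
Take certificates $a_{i,s}$ witnessing the asymptotic bounds. Their tops are uniformly bounded, by \eqref{E:bound}. Lemma \ref{L:trim} gives new certificates whose tops are at most $\hat a_{i,s}+\delta/2$ everywhere, and at most $\delta$ outside a finite set $\Gamma_s$.

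Choose $L=\{s_1<s_2<\cdots\}$ so that $\hat a_{i,s_k}\le\pi_i+\delta/2$ on $\Gamma\cup\Gamma_{s_1}\cup\dots\cup\Gamma_{s_{k-1}}$ for all $i$. At each label there is then at most one $s\in L$ for which one of the new tops exceeds the corresponding $\pi_i+\delta$. On $\Gamma$ there is none.

Apply Proposition \ref{P:glue} to the vectors $N^{-1}\sum_ic_ix_{i,s}$, $s\in G$, with
$$b(J)(l,r)=\Big(\frac{\#(J\cap[1,N])}N\Big)^{1/p_l}\big(\rho(l,r)+\delta\|c\|_1\big).$$
This is a control, since the first factor is nonincreasing in $l$. Moreover $b(\{k\})\ge N^{-1}\sum_ic_i(\pi_i+\delta)$ for $k\le N$.
\end{proof}

For example, $(e_s)$ has asymptotic bound $2w$, and $D_{N_j}w\le1/m_j$. Therefore
\begin{equation}\label{E:upper}
\|e_1+\dots+e_{N_j}\|\le10N_j/m_j.
\end{equation}

\section{Block sequences with smallest profile}

By Lemma \ref{L:collapse}, every certificate of a normalized vector has top at least $w$. We now show that, up to a constant, this bound is attained asymptotically in every block cone.

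\begin{prop}\label{P:small}
Every block cone $Y$ contains a normalized block sequence with asymptotic bound $10w$.
\end{prop}

Give $\cC$ the pointwise topology. It is separable and metrizable, and the sets $\{t\le M\}$ are compact. Recall that closed sets $\cQ_s\subset\cC$ converge to $\cQ$ in the sense of Kuratowski if every point of $\cQ$ is a limit of points $\pi_s\in\cQ_s$, and every cluster point of a sequence $\pi_s\in\cQ_s$ lies in $\cQ$. Since $\cC$ is locally compact, this is convergence in a compact metrizable topology on its closed subsets \cite[Chapter 5]{Be}.

Put $\|\cQ\|=\min_{\pi\in\cQ}t(\pi)$. If $\cQ_s\to\cQ$ and $\|\cQ_s\|$ is bounded, then $\cQ\ne\emptyset$ and $\|\cQ_s\|\to\|\cQ\|$.

Let $\cQ(x)$ be the set of tops of certificates of $x$. It is closed and convex, and $\|\cQ(x)\|=\|x\|$. A \emph{limit set} is a nonempty limit of sets $\cQ(x_s)$, where $(x_s)$ is a block sequence in $Y$. Each limit set is convex and stable under $\pi\mapsto\pi^{[j]}$. Positive multiples of limit sets are limit sets. By a diagonal argument, so are their nonempty limits.

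\begin{lem}\label{L:limit}
Let $\cQ$ be a limit set, $N\in\N$, and
$$\cR=\{\rho\in\cC:\rho\ge D_N\pi\text{ for some }\pi\in\cQ\}.$$
There is a limit set $\cQ'\subset\cR$ such that for each $\rho\in\cR$ some element of $\cQ'$ is at most $C\rho$.
\end{lem}

\begin{proof}
Let $\cQ=\lim\cQ(x_s)$. Choose a dense sequence $(\rho_i)$ in $\cR$, and $\pi_i\in\cQ$ with $\rho_i\ge D_N\pi_i$. Each $\pi_i$ is an asymptotic bound for $(x_s)$. Let finite sets $\Gamma_k$ increase to $A$.

Apply Lemma \ref{L:average} with $x_{i,s}=x_s$ for $i\le k$. We obtain successive vectors $y_k$, each an average of $N$ of the $x_s$, such that for every $i\le k$ some element of $\cQ(y_k)$ is at most $C(\rho_i+1/k)$ on $\Gamma_k$. Pass to a subsequence so that $\cQ(y_k)\to\cQ'$. Compactness gives the last assertion for each $\rho_i$, and then for each $\rho\in\cR$.

Let $\rho\in\cQ'$, say $\rho=\lim\hat a_k$ with $a_k$ a certificate of $y_k$. Let $E_{k,1},\dots,E_{k,N}$ be the ranges of the summands of $y_k$. Along a subsequence, each $Na_k(E_{k,i})$ converges to an element of $\cQ$. The average $\pi$ of these $N$ limits belongs to $\cQ$. H\"older's inequality and \eqref{E:super} give $D_N\pi\le\rho$.
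\end{proof}

\begin{proof}[Proof of Proposition \ref{P:small}]
Call a limit set $\cQ$ \emph{$r$-good} if $\|\cQ\|=1$ and for each $\pi\in\cQ$ there is $\pi'\in\cQ$ with
$$\pi'\le C\pi\ \text{ everywhere},\qquad\pi'\le10t(\pi)w\ \text{ on the ranks below }r.$$
It suffices to find an $r$-good limit set for each $r$. Indeed, taking $t(\pi)=1$ and diagonalizing then gives the required sequence.

Every limit set of norm $1$ is $0$-good. Suppose $\cQ$ is $r$-good. Fix $j\ge2$ with $M_j=\emptyset$, and let $\cQ_j$ be the set given by Lemma \ref{L:limit} for $N=N_j$. The inclusion $\cQ_j\subset\cR$ shows that $\|\cQ_j\|>0$. Fix $\rho\in\cQ_j$, and put $t=t(\rho)$ and
$$\Delta=\{(l,n):l<j,\ n\le r\}\cup\{(l,n):l>j,\ n<r\}.$$
Let $\rho'=\min(\rho,2tw)$ on $\Delta$, and $\rho'=\rho$ elsewhere.

We claim that $\rho'$ is a profile. Since $\rho\le2t=T_1(\rho)$, and $\Delta$ meets each level in an initial segment, (P1) holds and all the numbers $\Lambda_i$ are unchanged. So (P2) needs to be checked only when $F^{\mu,i}_{h,n}$ involves a value which has been lowered, say at $(l,s+n)$ with $\mu(l,s)>0$. Then $h\ne j$, because $M_j=\emptyset$. Also $n<s+n\le r$. Hence $(h,n)\in\Delta$, and by \eqref{E:par},
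$$F^{\mu,i}_{h,n}(\rho')\ge\frac1h\Big(\frac{\gamma_h}{\gamma_l}\Big)^n\frac{2t\gamma_l^{s+n}}{m_l}\ge\frac{2t\gamma_h^n}{m_h}\ge\rho'(h,n).$$
This proves the claim.

Choose $\pi\in\cQ$ with $D_N\pi\le\rho$. On the levels $l\ge j$ we have $\pi\le N^{1/q_j}\rho\le2\rho$. So $\pi^{[j]}\le T_j(\pi)\le4m_jt$. Apply $r$-goodness to $\pi^{[j]}$. We obtain $\pi'\in\cQ$ such that
\begin{itemize}
\item $\pi'\le20m_jt$ everywhere;
\item $\pi'\le40m_jtw$ on the ranks below $r$;
\item $\pi'\le\kappa_j\rho$ on the levels $l\ge j$, where $\kappa_j=C_jN_j^{1/q_j}$.
\end{itemize}
The first two bounds give $D_N\pi'\le40t/m_j$ on the levels below $j$ and on $\Delta$. Hence $D_N\pi'\le\kappa_j\rho'+40t/m_j$ everywhere. The right side is a profile, so $\cQ_j$ has an element which is at most
\begin{equation}\label{E:improve}
C(\kappa_j\rho'+40t/m_j).
\end{equation}

This conclusion is homogeneous in $\rho$, so it also holds for $\cQ_j/\|\cQ_j\|$. Let $\cQ_\infty$ be a limit of these sets along a sequence of levels $j\to\infty$ with $M_j=\emptyset$. Given $\rho\in\cQ_\infty$, approximate it by elements of these sets, apply \eqref{E:improve}, and take a cluster point. Since $\kappa_j\to1$, the resulting element of $\cQ_\infty$ is at most $C\rho$ everywhere, and at most $10t(\rho)w$ on the ranks up to $r$. So $\cQ_\infty$ is $(r+1)$-good.
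\end{proof}

\section{Construction of complemented sublattices}\label{S:sub}

Fix a block cone $Y$. A \emph{dual vector} for $y\in\coo^+$ is a vector $g\in\coo^+$ with $\supp g\subset\supp y$ and $\la g,y\ra=1$.

\subsection{Realizing one profile}

\begin{lem}\label{L:one}
Let $\rho$ be a profile with $w\le\rho\le1$, and let $G$ be a finite set of labels of positive rank. Then $Y$ contains a block sequence $(u_s)$ with asymptotic bound $50\rho$, which has dual vectors $f_s$ such that
$$\rho(\alpha)\la f_s,x\ra\le4\,a(\ran u_s)(\alpha)$$
for all $\alpha\in G$, all $x\in\coo^+$ and all certificates $a$ of $x$.
\end{lem}

\begin{proof}
For $\alpha\in G$ choose a rational $\lambda_\alpha\in[1/\rho(\alpha),2/\rho(\alpha)]$. Let $h\ge2$ be one of the infinitely many levels with $M_h=\{\lambda_\alpha1_{\{\alpha\}}:\alpha\in G\}$. Since $\Lambda_j(\rho)\ge1$ for all $j$, we have $F_{h,0}(\rho)\ge1$.

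Let $\rho^h$ equal $\rho$ on the levels below $h$, and $m_hw$ on the others. It is a profile, by \eqref{E:Fshift} at level $h$ and by \eqref{E:Fw} above it. Also $\rho^h\ge D_{N_h}(m_hw)$.

Take $(x_k)$ from Proposition \ref{P:small}, with dual vectors $x_k^*$ of norm one in $X^*$. Given a finite set $\Gamma$ and $\delta>0$, Lemma \ref{L:average} provides a set $H$ of $N_h$ arbitrarily large indices such that
$$u=\frac{m_h}{N_h}\sum_{k\in H}x_k$$
has a certificate with top at most $50\rho^h+\delta$ on $\Gamma$. The vector $f=m_h^{-1}\sum_{k\in H}x_k^*$ is dual to $u$. By Lemma \ref{L:collapse}, H\"older's inequality and (P2),
$$\la f,x\ra\le\sum_{k\in H}a(\ran x_k)(h,0)\le2a(\ran u)(h,0)\le2\lambda_\alpha a(\ran u)(\alpha).$$
Choose such vectors successively, with $h\to\infty$, $\Gamma\uparrow A$ and $\delta\to0$.
\end{proof}

\subsection{Realizing a convex family of profiles}

A \emph{convex block} on a finite interval $I$ is a finite family $\Omega_1,\dots,\Omega_d$ of nonempty convex subsets of $\R_+^I$, none of which has $0$ in its closure. For $c\in\R_+^d$ put
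$$\cQ_\Omega(c)=\bigcup\Big\{\cQ\Big(\sum c_iz_i\Big):z_i\in\Omega_i\Big\},\qquad R(c)=\inf\{t(\pi):\pi\in\cQ_\Omega(c)\}.$$
These sets decrease as $c$ increases. By convexity, $\cQ_\Omega(c)+\cQ_\Omega(c')\subset\cQ_\Omega(c+c')$. By Lemma \ref{L:collapse}, $\cQ_\Omega(c)$ is stable under $\pi\mapsto\pi^{[j]}$, and its elements are at least $R(c)w$.

\begin{prop}\label{P:finite}
Let $\Omega_1,\dots,\Omega_d$ be a convex block, let $\Gamma\ni(1,0)$ be finite, and let $\delta>0$. There are disjointly supported $y_1,\dots,y_d\in Y$, with dual vectors $g_i$, supported in a finite interval $E$ which starts arbitrarily far out, such that
\begin{itemize}
\item[(a)] if $c\in\R_+^d$ and $\pi\in\cQ_\Omega(c)$, then $\sum c_iy_i$ has a certificate with top at most $500(\pi+\delta t(\pi))$ on $\Gamma$;
\item[(b)] if $a$ is a certificate of $x\in\coo^+$, $c=(\la g_i,x\ra)_i$ and $v=64a^*(E)$, then some $\pi\in\cQ_\Omega(c)$ satisfies $\pi\le v+\delta t(v)$ on $\Gamma$.
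\end{itemize}
\end{prop}

\begin{proof}
After rescaling the $\Omega_i$ we may assume that $R(e_i)=1$, so $\max c_i\le R(c)$.

\emph{Step 1: finitely many inequalities.} Call $(\varphi,\nu)\in\R_+^d\times\Q_+^\Gamma$ \emph{valid} if $\sup\{\la\varphi,c\ra:R(c)=1\}=1$ and
\begin{equation}\label{E:valid}
\la\varphi,c\ra\le\la\nu,\pi\ra\quad\text{for all }c\in\R_+^d,\ \pi\in\cQ_\Omega(c).
\end{equation}
Let $U$ be the set of $(c,v)\in\R_+^d\times\R^\Gamma$ such that some $\pi\in\cQ_\Omega(c)$ satisfies $\pi<v$ on $\Gamma$. Small vectors $c$ have small elements in $\cQ_\Omega(c)$. Hence $U$ is relatively open, and $(c,v)\in\overline U$ implies $(c,v+\delta)\in U$.

The set $\overline U$ is a closed convex cone. So a nonnegative point outside it violates an inequality $\la\varphi,c\ra\le\la\nu,v\ra$ which holds on $\overline U$. Since $v$ may be increased within $U$, we have $\nu\ge0$. Since coordinates of $c$ may be replaced by $0$, we can replace $\varphi$ by its positive part, which is nonzero. After normalizing and slightly increasing $\nu$, the point violates the inequality of a valid pair.

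Apply this to the compact set of those $(c,v)\in[0,1]^d\times[0,2]^\Gamma$ with $(c,v+\delta)\notin U$, and add the valid pairs $(e_i,1_{\{(1,0)\}})$. By \eqref{E:bound} and homogeneity, we obtain finitely many valid pairs $(\varphi_b,\nu_b)$, $b\in B$, with the following property.
\begin{itemize}
\item[$(*)$] If $c\in\R_+^d$ and a profile $v$ satisfy $\la\varphi_b,c\ra\le\la\nu_b,v\ra$ for all $b$, then some $\pi\in\cQ_\Omega(c)$ is at most $v+\delta t(v)$ on $\Gamma$.
\end{itemize}

\emph{Step 2: the levels.} Define $\mu_b(l,s+1)=2\nu_b(l,s)$ for $(l,s)\in\Gamma$, and $\mu_b=0$ elsewhere. By \eqref{E:valid}, \eqref{E:bound} and the normalization of $\varphi_b$, the sum of $\nu_b$ is at least $1/2$. So $\mu_b$ is a test.

Choose $j\ge d$ above all levels in $\Gamma$, with $d\le m_{j-1}$ and $d/m_j\le\delta$. Choose distinct levels $h_b\ge j$ with $M_{h_b}=\{\mu_b\}$. We claim that
\begin{equation}\label{E:claim}
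F_{h_b,0}(\pi)\ge\la\varphi_b,c\ra\qquad(\pi\in\cQ_\Omega(c)).
\end{equation}
First, $\Lambda_k(\pi)\ge R(c)\ge\la\varphi_b,c\ra$ for all $k$. Next, given $k<h_b$, write $\Lambda_k(\pi)=T_i(\pi)$ with $i\le k$. By \eqref{E:bound}, $\pi^{[i]}\le\Lambda_k(\pi)$. So (P1) and \eqref{E:valid} give
$$F^{\mu_b,k}_{h_b,0}(\pi)\ge\la\nu_b,\pi^{[i]}\ra\ge\la\varphi_b,c\ra,$$
which proves \eqref{E:claim}.

\emph{Step 3: the vectors.} For $c\in\R_+^d$ put $\omega_c(h_b,n)=\gamma_{h_b}^n\la\varphi_b,c\ra$, and $\omega_c=0$ on the other levels. Let $\rho_i$ equal $1$ on the levels below $j$, and $\max(w,\omega_{e_i})$ on the others. Then $w\le\rho_i\le1$. Since $\mu_b$ is supported below level $j$, we have $F_{h_b,0}(\rho_i)\ge1$. So $\rho_i$ is a profile, by \eqref{E:Fshift} and \eqref{E:Fw}.

Apply Lemma \ref{L:one} to $\rho_i$ with $G=\{(h_b,1):b\in B\}$, obtaining $u_{i,s}$ and $f_{i,s}$. Pass to subsequences so that
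$$u_{1,1}<\dots<u_{d,1}<u_{1,2}<\dots<u_{d,2}<\cdots.$$
Apply Lemma \ref{L:average} with $\Gamma$ and $\delta/d$, and let $H$ consist of $N=N_j$ large elements of the resulting infinite set. Put
$$y_i=\frac1N\sum_{s\in H}u_{i,s},\qquad g_i=\sum_{s\in H}f_{i,s},\qquad E=\ran\Big(\sum_iy_i\Big).$$

\emph{Step 4: proof of \textup{(a)}.} We may assume that $R(c)=1$. Then $\pi\ge w$, $t(\pi)\ge1$ and $\|c\|_1\le d$. Let $\rho$ equal $\pi$ on the levels below $j$, and $\max(dw,\omega_c)$ on the others.

For $k<j$ we have $F^{\mu_b,k}_{h_b,0}(\rho)=F^{\mu_b,k}_{h_b,0}(\pi)$. The remaining terms defining $F_{h_b,0}(\rho)$ are at least $1$, because $\rho\ge w$. So \eqref{E:claim} holds for $\rho$ too, and $\rho$ is a profile by \eqref{E:Fshift} and \eqref{E:Fw}.

By \eqref{E:par}, $D_N(\sum c_i\rho_i)\le2\rho+\delta$. Lemma \ref{L:average} now gives a certificate of $\sum c_iy_i$ whose top on $\Gamma$ is at most
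$$5\big(50(2\pi+\delta)+\delta\big)\le500(\pi+\delta t(\pi)).$$

\emph{Step 5: proof of \textup{(b)}.} We have $\rho_i(h_b,1)\ge\varphi_b(i)/2$. By Lemma \ref{L:one}, \eqref{E:par}, (P2) and Lemma \ref{L:shift},
\begin{align*}
\la\varphi_b,c\ra&\le8\sum_{i\le d}\sum_{s\in H}a(\ran u_{i,s})(h_b,1)\le16\,a(E)(h_b,1)\\
&\le16\,F^{\mu_b,1}_{h_b,1}(a(E))\le64\sum_{(l,s)\in\Gamma}\nu_b(l,s)\,a(E)(l,s+2)\le\la\nu_b,v\ra.
\end{align*}
Now apply $(*)$.
\end{proof}

\subsection{Infinite systems}

\begin{defin}
A \emph{system} is a sequence $\Omega=(\Omega_i)_{i\in\N}$, together with a partition of $\N$ into finite intervals $J_1<J_2<\cdots$ and finite intervals $I_1<I_2<\cdots$, such that $(\Omega_i)_{i\in J_k}$ is a convex block on $I_k$. We denote by $X(\Omega)$ the lattice with norm \eqref{E:intro}.

A lattice $U$ is a \emph{retract} of a lattice $V$ with constant $K$ if there are disjointly supported $y_i\in\coo^+$, with dual vectors $g_i$, such that the maps
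$$J:U\to V,\quad Jc=\sum c_iy_i,\qquad P:V\to U,\quad Px=(\la g_i,x\ra)_i,$$
have norm at most $K$.
\end{defin}

\begin{thm}\label{T:retract}
For every system $\Omega$, each of $X$ and $X(\Omega)$ is a retract of the other, with an absolute constant.
\end{thm}

\begin{proof}
We first show that $X(\Omega)$ is a retract of $X$, with the vectors $y_i$ in any given block cone $Y$. Put $\Gamma_0=\{(1,0)\}$. At step $k$ apply Proposition \ref{P:finite} to the $k$-th convex block, with $\Gamma_{k-1}$ and $\delta=2^{-k}$. This gives $y_i,g_i$ for $i\in J_k$, supported in an interval $E_k$ beyond the previous ones. Then put
$$\Gamma_k=\Gamma_{k-1}\cup\Gamma\big(\max(\#E_k,\#I_k),2^{-k}\big).$$

It suffices to estimate $J$ and $P$ on $\coo^+$. Let $c\in\coo^+$, let $z_i\in\Omega_i$, and let $a$ be a certificate of $\sum c_iz_i$. For an interval $G$ let $I_G$ be the smallest interval containing the $I_k$, $k\in G$, and define $E_G$ likewise. By Proposition \ref{P:finite}(a) with $\pi=a(I_k)$, Corollary \ref{C:compare} applies to the vectors $\sum_{i\in J_k}c_iy_i$ and the control $G\mapsto500a(I_G)$. Hence $\|J\|\le10^4$.

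Now let $a$ be a certificate of $x\in\coo^+$, and put $c=Px$. Proposition \ref{P:finite}(b) gives $z_i\in\Omega_i$ such that Corollary \ref{C:compare} applies to the vectors $\sum_{i\in J_k}c_iz_i$ and the control $G\mapsto64a^*(E_G)$. Since $t(a^*(\N))\le128t(\hat a)$, we get $\|P\|\le20\cdot64\cdot128$.

For the converse, note that $X$ is the lattice of the system $(\{e_n\})_n$. Apply the first part to this system and to the block cone generated by $(y_{\min J_k})_k$. We obtain $y_n',g_n'$ and maps $J',P'$. Since $JPy_n'=y_n'$, the vectors $Py_n'$ are disjointly supported, and $(\la g_n',y_i\ra)_i$ is dual to $Py_n'$. The associated maps are $PJ'$ and $P'J$.
\end{proof}

\section{The space $Z_q$ and its subquotients}\label{S:Z}

\subsection{The Calder\'on product}

Fix $q>2$ and put $\theta=1-2/q$. For a lattice $U$ let $U_\theta$ be the lattice with
$$\|x\|_{U_\theta}^2=\inf\big\{\|z\|_U^\theta\|v\|_1^{1-\theta}:z,v\in\coo^+,\ |x|^2\le z^\theta v^{1-\theta}\big\}.$$
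This is the $2$-convexification of the Calder\'on product $U^\theta\ell_1^{1-\theta}$ \cite{Ca}. So it is $2$-convex with constant $1$.

It is also $q$-concave with constant $1$. Indeed, suppose that $(\sum_k|x_k|^q)^{2/q}\le z^\theta v^{1-\theta}$. Put $v_k=v|x_k|^q/\sum_l|x_l|^q$, where $0/0=0$. Then $|x_k|^2\le z^\theta v_k^{1-\theta}$, and so $\sum\|x_k\|_{U_\theta}^q\le\|z\|_U^{\theta q/2}\|v\|_1$.

We define $Z=Z_q=X_\theta$. Its basis is normalized and $1$-spreading, so $Z\simeq Z\oplus Z$. A lattice which is $2$-convex and $q$-concave with constants $1$ is uniformly convex and uniformly smooth, and has type $2$ and cotype $q$ \cite[II, Section 1.f]{LT}.

\begin{lem}\label{L:interp}
If $U$ is a retract of $V$ with constant $K\ge1$, then the identity of $U_\theta$ factors through $V_\theta$ by maps of norm at most $K$.
\end{lem}

\begin{proof}
The vector $\lambda_i=y_ig_i$ has sum $1$. On its support put $\tilde y_i=(y_i^\theta\lambda_i^{1-\theta})^{1/2}$ and $\tilde g_i=\lambda_i/\tilde y_i$, and extend both by $0$. These vectors are biorthogonal. If $|c|^2\le z^\theta v^{1-\theta}$, then
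$$\Big|\sum c_i\tilde y_i\Big|^2\le(Jz)^\theta\Big(\sum v_i\lambda_i\Big)^{1-\theta}.$$
If $|x|^2\le z^\theta v^{1-\theta}$, then H\"older's inequality gives, with sums over $\supp\lambda_i$,
$$|\la\tilde g_i,x\ra|^2\le\sum\lambda_i\frac{|x|^2}{\tilde y_i^2}\le\sum(g_iz)^\theta v^{1-\theta}\le\la g_i,z\ra^\theta\Big(\sum v\Big)^{1-\theta}.$$
The supports are disjoint, so both required estimates follow.
\end{proof}

The next argument combines the repetition device and the decomposition method of Pe\l czy\'nski \cite{P} with the Cantor--Bernstein principle for unconditional bases of Mityagin \cite{M}.

\begin{prop}\label{P:iso}
For every system $\Omega$, the space $X(\Omega)_\theta$ is isomorphic to $Z$, with an absolute constant.
\end{prop}

\begin{proof}
Put $V=X(\Omega)_\theta$. A \emph{repetition} of $\Omega$ is a system made of translates of the convex blocks of $\Omega$, each used infinitely often.

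Since $X$ is $1$-spreading, for any two repetitions there are injections $f,g:\N\to\N$ which identify the lattice of each isometrically with a coordinate subspace of the other. The proof of the Cantor--Bernstein theorem gives partitions $\N=G_1\cup G_2=H_1\cup H_2$ with $f(G_1)=H_1$ and $g(H_2)=G_2$. Passing to a coordinate subspace commutes with $U\mapsto U_\theta$. So the spaces $X(\Omega')_\theta$, for $\Omega'$ a repetition, are mutually $4$-isomorphic. Let $W$ be one of them.

A repetition splits into two repetitions, and also into a repetition and a copy of $\Omega$. Hence $W\simeq W\oplus W$ and $W\simeq W\oplus V$.

By Theorem \ref{T:retract} and Lemma \ref{L:interp}, $Z$ is isomorphic to complemented subspaces of $V$ and of $W$, and $W$ to one of $Z$. Since $Z$ and $W$ are isomorphic to their squares, it follows that $V\simeq V\oplus Z$ and $W\simeq W\oplus Z\simeq Z$. Therefore $V\simeq V\oplus W\simeq W\simeq Z$. All constants are absolute.
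\end{proof}

For a finite family $(\xi_i)$ in $Z$ write $\sigma(\xi_i)=\|(\sum|\xi_i|^2)^{1/2}\|_Z$.

\begin{cor}\label{C:square}
Let $H=(H_i)$ be a system. The completion of $\coo$ under
$$\|c\|_H=\inf\{\sigma(c_iu_i):u_i\in H_i\}$$
is isomorphic to $Z$, with an absolute constant.
\end{cor}

\begin{proof}
For $i\in J_k$ let $\Omega_i$ be the set of $z\in\R_+^{I_k}$ such that $u^2\le z^\theta v^{1-\theta}$ for some $u\in H_i$ and some $v\ge0$ with $\|v\|_1\le1$. The square is convex and the weighted geometric mean is concave, so $\Omega_i$ is convex. It is nonempty and bounded away from $0$. By Proposition \ref{P:iso}, it suffices to show that $\|\cdot\|_H$ is the norm of $X(\Omega)_\theta$.

Suppose that $|c_i|^2\le b_i^\theta\beta_i^{1-\theta}$. Let $z_i\in\Omega_i$, with witnesses $u_i,v_i$. H\"older's inequality gives
$$\sum|c_i|^2u_i^2\le\Big(\sum b_iz_i\Big)^\theta\Big(\sum\beta_iv_i\Big)^{1-\theta}.$$
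Hence $\|c\|_H\le\|c\|_{X(\Omega)_\theta}$.

Conversely, suppose that $f=\sum|c_i|^2u_i^2\le z^\theta v^{1-\theta}$. For $c_i\ne0$ put $\lambda_i=|c_i|^2u_i^2/f$ and $\beta_i=\|\lambda_iv\|_1>0$, and define $b_i$ by $|c_i|^2=b_i^\theta\beta_i^{1-\theta}$. Then
$$u_i^2\le(\lambda_iz/b_i)^\theta(\lambda_iv/\beta_i)^{1-\theta},$$
so $z_i=\lambda_iz/b_i\in\Omega_i$. Since $\sum b_iz_i\le z$ and $\sum\beta_i\le\|v\|_1$, the reverse inequality follows.
\end{proof}

\subsection{Unconditional sequences in quotients}

Let $Q$ be a quotient map from $Z$ onto a space $G$, and let $(f_i)$ be a normalized $K$-unconditional basic sequence in $G$. Write $P_r$ for the projection of $Z$ onto the first $r$ coordinates. For a finite family put $\Rad(g_i)=(\mathbb E\|\sum\vp_ig_i\|^2)^{1/2}$, where the $\vp_i$ are independent random signs.

We use two standard facts. First, $q$-concavity and Khintchine's inequality give
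\begin{equation}\label{E:rad}
\Rad(\xi_i)\le\sqrt q\,\sigma(\xi_i).
\end{equation}
Second, every finite family $(g_i)$ in $G$ has lifts $\xi_i\in Z$ with
\begin{equation}\label{E:lift}
Q\xi_i=g_i,\qquad\sigma(\xi_i)\le2\Rad(g_i).
\end{equation}
To see this, lift $\sum\vp_ig_i$ to a vector $\xi(\vp)$ of at most twice its norm, and put $\xi_i=\mathbb E\,\vp_i\xi(\vp)$. Bessel's inequality gives $\sum|\xi_i|^2\le\mathbb E|\xi(\vp)|^2$, and $2$-convexity yields \eqref{E:lift}.

The next lemma is a square function form of the blocking technique of Johnson and Zippin \cite{JZ,J}.

\begin{lem}\label{L:block}
Let $\vp>0$.
\begin{itemize}
\item[(a)] For each $s$ there is $n$ with the following property. For every finite family $(\xi_i)$ with $Q\xi_i\in[f_k:k>n]$, there are $s'\ge s$ and $(u_i)$ with $Qu_i=QP_{s'}\xi_i$ and $\sigma(u_i)\le\vp\sigma(\xi_i)$.
\item[(b)] For each $n$ there is $r$ with the following property. If $Q\xi\in[f_k:k\le n]$, there are $r'\le r$ and $u$ with $Qu=Q(\xi-P_{r'}\xi)$ and $\|u\|\le\vp\|\xi\|$.
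\end{itemize}
\end{lem}

\begin{proof}
(a) We claim that for each $s$ and $\eta>0$ there is $n>s$ such that
\begin{equation}\label{E:head}
\|QP_s\xi\|\le\|(P_n-P_s)\xi\|+\eta\|\xi\|\quad\text{whenever }Q\xi\in[f_k:k>n].
\end{equation}
Otherwise take a normalized counterexample for each $n$, and a weak limit $\xi$ of a subsequence. Then $Q\xi=0$, and $\|QP_s\xi\|\ge\|(P_m-P_s)\xi\|+\eta$ for all $m>s$. This contradicts $QP_s\xi=-Q(\xi-P_s\xi)$.

Put $\eta=\vp/(4\sqrt q)$ and choose $m\ge\eta^{-q}$. Use the claim to find $s=s_0<s_1<\dots<s_m=n$ such that \eqref{E:head} holds for each pair $(s_l,s_{l+1})$. Given $(\xi_i)$, $q$-concavity provides $l<m$ with $\sigma((P_{s_{l+1}}-P_{s_l})\xi_i)\le\eta\sigma(\xi_i)$. Apply \eqref{E:head} to $\sum\vp_i\xi_i$ and use \eqref{E:rad}. This gives $\Rad(QP_{s_l}\xi_i)\le\vp\sigma(\xi_i)/2$, and \eqref{E:lift} finishes the proof.

(b) Otherwise there are normalized $\xi_r$ with $Q\xi_r\in[f_k:k\le n]$ and $\|Q(\xi_r-P_{r'}\xi_r)\|\ge\vp$ for all $r'\le r$. Pass to a subsequence with weak limit $\xi$. Then $Q\xi_r\to Q\xi$ and $P_{r'}\xi_r\to P_{r'}\xi$ in norm. So $\|Q(\xi-P_{r'}\xi)\|\ge\vp$ for all $r'$, which is impossible.
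\end{proof}

\begin{proof}[Proof of Theorem \ref{T:main}]
We prove (b) for the space $[f_i:i\in\N]$.

Put $s_1=s_2=n_0=0$ and $n_1=1$. Given $n_k$, put $J_k=(n_{k-1},n_k]$ and $d_k=\#J_k$. Choose $r_k>s_k$ by Lemma \ref{L:block}(b), for $n_k$ and $\vp=4^{-k}d_k^{-2}/2$. Put $s_{k+2}=r_k$, and choose $n_{k+1}>n_k$ by Lemma \ref{L:block}(a), for $s_{k+2}$ and $\vp=4^{-k-2}$. The intervals $I_k=(s_k,r_k]$ satisfy $I_k<I_{k+2}$.

Define a sublinear map $W_k:Z\to\R_+^{r_k+1}$ by
$$W_k\xi=2^k|P_{s_k}\xi|+|I_k\xi|+2^kd_k\|\xi-P_{r_k}\xi\|\,e_{r_k+1}.$$
From now on let $k$ range over the integers of one parity. Let $\widetilde W_k$ be $W_k$ followed by a translation, chosen so that these maps take values on successive intervals. For $i\in J_k$ let $H_i$ consist of the vectors on the $k$-th of these intervals which dominate $\widetilde W_k\xi$ for some $\xi$ with $Q\xi=f_i$. The set $H_i$ is convex. It is bounded away from $0$, because $1\le\|\xi\|\le2\|W_k\xi\|$. So $H$ is a system, after reindexing.

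We claim that for finitely supported $c$ on the union of these $J_k$,
\begin{equation}\label{E:final}
\frac1{8K}\|c\|_H\le\Big\|\sum c_if_i\Big\|\le3K\sqrt q\,\|c\|_H.
\end{equation}
In what follows $i$ ranges over $\supp c$, and $k$ is the index with $i\in J_k$. Note that $\|c\|_H$ is the infimum of $\sigma(\widetilde W_k\xi_i)$ over all lifts $\xi_i$ of $c_if_i$.

Take any such lifts and put $\tau=\sigma(\widetilde W_k\xi_i)$. Since the basis is spreading, $\sigma(I_k\xi_i)\le\tau$. For fixed $k$, the family $(P_{s_k}\xi_i)_{i\in J_k}$ has $\sigma$-norm at most $2^{-k}\tau$, and each $\|\xi_i-P_{r_k}\xi_i\|$ is at most $2^{-k}\tau/d_k$. Hence $\sigma(\xi_i)\le3\tau$. Unconditionality and \eqref{E:rad} give the right inequality in \eqref{E:final}.

For the left one, use \eqref{E:lift} to choose lifts with $\beta=\sigma(\xi_i)\le2K\|\sum c_if_i\|$. Apply Lemma \ref{L:block}(a) to each family $(\xi_i)_{i\in J_k}$; for $k\le2$ there is nothing to do. We obtain new lifts
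$$\xi_i'=\xi_i-P_{s_k'}\xi_i+u_i,\qquad s_k'\ge s_k,\qquad\sigma\big((u_i)_{i\in J_k}\big)\le4^{-k}\beta.$$
They have norm at most $2\beta$. Lemma \ref{L:block}(b) then gives lifts
$$\xi_i''=P_{r_i'}\xi_i'+u_i',\qquad r_i'\le r_k,\qquad\|u_i'\|\le4^{-k}d_k^{-2}\beta.$$
Now $W_k\xi_i''\le|I_k\xi_i|+2^k|P_{r_k}u_i|+W_ku_i'$, and $\|W_ku_i'\|\le2^{1-k}\beta/d_k$. Therefore
$$\|c\|_H\le\sigma(\widetilde W_k\xi_i'')\le\beta+\sum_k3\cdot2^{-k}\beta\le4\beta,$$
which proves \eqref{E:final}.

By Corollary \ref{C:square}, the $f_i$ belonging to the intervals $J_k$ of either parity span a space isomorphic to $Z$. By unconditionality, $[f_i:i\in\N]\simeq Z\oplus Z\simeq Z$, with a constant depending only on $q$ and $K$. This proves (b).

To complete (a), suppose that $Z$ contains $\ell_p$. Then $Z\simeq\ell_p$ by (b). The basis of $Z$ is weakly null and spreading, so it is equivalent to the basis of $\ell_p$. Put $\psi(N)=\|e_1+\dots+e_N\|_Z^2$. By \eqref{E:upper}, $\psi(N_j)\le(10/m_j)^\theta N_j$, so $p>2$. On the other hand, if $z^\theta v^{1-\theta}\ge1$ on $[1,N]$, then H\"older's inequality and \eqref{E:lower} give
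$$N\le\big(N^{1/q_j}m_j\|z\|_X\big)^\theta\|v\|_1^{1-\theta}.$$
So $\psi(N)\ge N^{1-1/q_j}/m_j$ for all $N$ and $j$, which forces $p\le2$. This is a contradiction.
\end{proof}

\section{Consequences of the main theorem}

\subsection{Duality}

The duals of the subquotients of a reflexive space are, up to isometry, the subquotients of its dual. A reflexive space has an unconditional basis exactly when its dual has one. This gives the following.

\begin{cor}
For each $1<p<2$ there is a uniformly convex, unconditionally homogeneous space of type $p$ and cotype $2$ which is not isomorphic to $\ell_2$. No space $\ell_r$ is isomorphic to a subquotient of $Z_q$ or of $Z_q^*$.
\end{cor}

Type $2$ and cotype $2$ cannot be achieved together, since by Kwapie\'n's theorem they characterize Hilbert space.

\subsection{Applications to Gowers' program}

Every infinite dimensional subspace of $Z_q$ contains an unconditional basic sequence. So $Z_q$ is minimal, and is of type (6). Disjointly supported sequences are $1$-unconditional, which gives the next statement.

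\begin{cor}
The uniformly convex lattice $Z_q$ is uniformly isomorphic to all its subspaces spanned by infinite disjointly supported sequences, and contains no $\ell_p$.
\end{cor}

Thus the block homogeneous problem has a negative answer even if uniform convexity, uniform constants and arbitrary disjoint supports are imposed together. Moreover, no dichotomy can separate the classical spaces from all others by producing two nonisomorphic unconditional subspaces or quotients in the nonclassical case.

The diversity guaranteed by Theorem \ref{T:F} appears inside a single isomorphism class: $Z_q$ has continuum many normalized unconditional bases, no two of which are permutatively equivalent.

\subsection{The role of unconditionality}

Let a space have an unconditional basis and finite cotype, and contain no copy of $\ell_2$. By \cite{KT}, it has a subspace with an unconditional decomposition into two dimensional spaces, but with no unconditional basis. Hence a space with an unconditional basis and finite cotype which is isomorphic to all its infinite dimensional subspaces with such a decomposition is isomorphic to $\ell_2$. Theorem \ref{T:main} shows that this characterization fails for one dimensional summands, even when all subquotients are allowed.

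\subsection{Open problems}

Our gluing argument depends on the order of the coordinates.

\begin{prob}
Is $\ell_2$ the only unconditionally homogeneous space with a symmetric basis?
\end{prob}

The Calder\'on product uses a fixed exponent, and it treats the space and its dual differently.

\begin{prob}
Is there a non-Hilbertian unconditionally homogeneous space of type $2$ which has cotype $q$ for every $q>2$? Is there a non-Hilbertian unconditionally homogeneous space which is isomorphic to its dual?
\end{prob}

\end{document}
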